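\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{condition}{Condition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{\bf Sublinear Identity and Equivalence Testing\\ by Conditional Screening}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A subcube query returns a draw from a distribution on $\{0,1\}^n$, conditioned
on the values of chosen coordinates. About $\sqrt n$ such queries suffice to
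test uniformity. For testing against a general known distribution (identity),
or against a second unknown one (equivalence), the best known bound is linear
in $n$. We show that neither problem needs linearly many queries. If the
nonzero conditional marginals of the known distribution are at least $\eta$,
then identity can be tested at total variation distance $\eps$ with
$\tO(\sqrt n/(\eta\eps^2))$ queries, whatever the unknown distribution. For
fixed $\eta$ this is optimal up to logarithms, and it covers Ising models of
bounded width at every fixed temperature. With no assumption on either
distribution, $\tO(n^{5/6}/\eps^3)$ queries suffice for identity and
$\tO(n^{14/15}/\eps^3)$ for equivalence. The tests condition on a random set of
coordinates and screen the rest. The overlap of two conditional draws tells
them which conditioning sets deserve attention.
\end{abstract}

\section{INTRODUCTION}

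High dimensional distributions are often available only through a sampler, such
as a Markov chain or a generative model. One would like to verify that the
sampler has the intended law, or that two samplers agree. With independent
draws alone, either task takes a number of observations exponential in the
dimension $n$. Many samplers, however, allow some coordinates to be clamped
while the others are drawn conditionally. Such a request is called a subcube
query, and it makes testing possible at polynomial cost.

Testing with conditional samples was introduced by \citet{CFGM} and
\citet{CRS}. \citet{BC} studied subcube queries and gave polynomial bounds for
identity testing, where one of the two distributions is known, and for
equivalence testing, where neither is. \citet{CCKLW} showed that testing
uniformity at total variation distance $\eps$ takes
$\widetilde\Theta(\sqrt n/\eps^2)$ queries, and \citet{CM} extended the method
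to hypergrids. These analyses rest on a Pisier-type inequality for the uniform
measure. For marginally bounded reference distributions, the test of
\citet{BCSV} gives $\tO(n/\eps^2)$. \citet{AFL} obtained $\tO(n/\eps^2)$ for
equivalence, and hence for identity, without conditions. The known lower bounds
come from product distributions: $\Omega(\sqrt n/\eps^2)$ for identity and
$\Omega(n^{3/4}/\eps)$ for equivalence \citep{CDKS}. To our knowledge it has
remained open whether either general problem can be solved with $o(n)$ queries.

Our approach comes from variable selection. \citet{BFV} proposed to condition
on a set of covariates and then screen each remaining covariate by its
conditional marginal contribution. They observed that conditioning has two
benefits, even when the set is chosen at random. It exposes variables whose
marginal signal is zero, and it weakens the correlations that make screening
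noisy. Both have counterparts in testing.

The first benefit concerns the signal. Let $\mu$ be uniform on $\{0,1\}^n$ and
let $\nu$ be uniform on the strings of even weight. Their means agree, yet once
$n-1$ coordinates are fixed, the means of the last coordinate differ by $1/2$.
In general, if $\mu$ and $\nu$ are far apart, then their conditional means must
separate somewhere along a random sequence of conditionings.

The second benefit concerns the noise. Comparing two mean vectors takes a
sample size proportional to the Frobenius norm of the covariance matrix. For an
equal mixture of the product distributions with biases $1/4$ and $3/4$, this
norm has order $n$. Fixing $O(\log n)$ coordinates identifies the component and
reduces the norm to order $\sqrt n$. Such a reduction holds on average for
every distribution, by the pinning lemma of \citet{Mon} and \citet{RT}.
\citet{AGR} and \citet{Auto} used it for parallel sampling, and our blocks of
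$\sqrt n$ steps are suggested by the latter paper.

The difficulty is that the signal need not occur at an average place. Think of
$\mu$ as uniform on $2^{n/2}$ random points, with $\nu$ reweighting these points
by random factors $1\pm1/2$. When far fewer than $n/2$ coordinates are fixed,
the weights average out. When far more are fixed, only one point is left. The
difference shows in a short window, which is also where the correlations are
largest, and a conditioning set of random size misses it. We prove that strong
correlations always leave a trace: some steps later, two conditional draws have
an unusually large overlap. Inspecting a coarse grid of conditioning sets is
therefore enough to locate the windows.

This paper turns these observations into tests with the following query
complexities. The last column refers to distributions whose nonzero conditional
marginals are bounded below by a constant.
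\begin{center}
\begin{tabular}{lccc}
\hline
 & Previous & Arbitrary distributions & Bounded marginals\\
\hline
Identity & $\tO(n/\eps^2)$ & $\tO(n^{5/6}/\eps^3)$ & $\widetilde\Theta(\sqrt n/\eps^2)$\\
Equivalence & $\tO(n/\eps^2)$ & $\tO(n^{14/15}/\eps^3)$ & $\tO(n^{2/3}/\eps^2)$\\
\hline
\end{tabular}
\end{center}
For identity, only the known distribution has to be bounded. In that case the
complexity is determined up to logarithms. The other three bounds are
sublinear, but we do not claim that their exponents are optimal.

Section 2 describes the model and the screening test. Section 3 gives its
properties, first for the population and then for samples. Section 4 presents
two ways of selecting conditioning sets, and Section 5 combines them into the
main results. All proofs are in the Appendix.

\section{CONDITIONAL SCREENING FOR TESTING}

\subsection{Subcube Queries}

Let $\mu$ and $\nu$ be distributions on $\{0,1\}^n$. A query names one of them
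and a subcube $\mC$, obtained by fixing some coordinates. It returns an
independent draw from that distribution conditioned on $\mC$. If $\mC$ has
probability zero, the answer may follow any fixed distribution depending on the
query. A test must accept when $\mu=\nu$ and reject when
$\TV(\mu,\nu)\ge\eps$, in each case with probability at least $2/3$. In
equivalence testing all queries are counted. In identity testing $\mu$ is
known, so queries to $\mu$ are free.

Throughout, $\eps\in(0,1)$, and $\gamma_0\in(0,\eps^2]$ is a target signal level
that will be chosen in Section 5. Put
\[
T=\lceil n\log(4n/\eps^2)\rceil,\qquad L=\lceil C_0\log(T/\gamma_0)\rceil ,
\]
where $C_0$ is a sufficiently large absolute constant. The letters $c,C$ denote
positive absolute constants that do not depend on $C_0$, and $\tO$ hides powers
of $L$.

\subsection{The Screening Test}

Toss a fair coin $\sigma\in\{0,1\}$. Draw $X$ from $\mu$ if $\sigma=0$ and from
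$\nu$ if $\sigma=1$. Let $I_1,I_2,\ldots$ be independent uniform indices in
$\{1,\ldots,n\}$, and define
\[
\mC_t=\{x:x_{I_s}=X_{I_s}\text{ for all }s\le t\},\qquad
\mF_t=\sigma(I_s,X_{I_s}:s\le t).
\]
We call $(\mC_t)$ the \emph{conditioning path}. Generating it takes one query.
Write $\mu_t,\nu_t$ for the two distributions conditioned on $\mC_t$. For each
of the $2n$ pairs $j=(i,y)$ with $y\in\{0,1\}$, let $\chi_j(x)=\one\{x_i=y\}$,
and let $\mu_{t,j},\nu_{t,j}$ be the means of $\chi_j$ under $\mu_t,\nu_t$.

Given a size $k$ and positive weights $u_j$, let $\Delta$ be the average of the
vector $\chi$ over $k$ draws from $\nu_t$, minus its average over $k$ draws from
$\mu_t$. Let $\Delta'$ be an independent copy of $\Delta$, and set
\begin{equation}\label{S}
S=\sum_j \Delta_j\Delta_j'/u_j .
\end{equation}
This is a split-sample version of the statistic of \citet{CQ}. The
\emph{screening test} at $\mC_t$ computes $L$ independent copies of $S$ and
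rejects if at least $2L/3$ of them are positive. It uses $4kL$ queries.

\section{SURE DETECTION PROPERTIES}

We first show that the conditioning path exposes the difference between $\mu$
and $\nu$ and keeps correlations small on average. We then describe what can be
learned from draws at a given subcube.

\subsection{Population Level}

Regard $\sigma$ as a response and the coordinates of $X$ as covariates. Let
\[
\pi_t=\E(\sigma|\mF_t),\qquad p_{t,j}=\E(\chi_j(X)|\mF_t),\qquad
v_{t,j}=\Cov(\sigma,\chi_j(X)|\mF_t).
\]
When $0<\pi_t<1$, we have $p_{t,j}=\pi_t\nu_{t,j}+(1-\pi_t)\mu_{t,j}$ and
$v_{t,j}=\pi_t(1-\pi_t)(\nu_{t,j}-\mu_{t,j})$. We measure the total conditional
marginal signal with and without standardization:
\[
G_t=\sum_j v_{t,j}^2/p_{t,j},\qquad
U_t=\|\Cov(\sigma,X|\mF_t)\|^2=\tfrac12\sum_jv_{t,j}^2 ,
\]
where $0/0=0$. Let $\tau$ be the first time at which $\pi_t\notin[1/4,3/4]$.

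\begin{thm}\label{reveal}
For all $\mu,\nu$ the following hold.
\begin{enumerate}
\item[(i)] $G_t^2/(4n)\le U_t\le G_t$.
\item[(ii)] $\E(\sum_{s\ge t}G_s/n\,|\,\mF_t)\le1/4$.
\item[(iii)] If $\TV(\mu,\nu)\ge\eps$, then
$\E\sum_{t<\tau\wedge T}G_t/n\ge\eps^2/32$.
\end{enumerate}
\end{thm}

The next result is a standardized form of the pinning lemma. For $\theta>0$,
define $\Phi_t(\theta)\ge0$ by
\[
\Phi_t(\theta)^2=\sum_{j,j'}
\frac{\Cov(\chi_j(X),\chi_{j'}(X)|\mF_t)^2}{(p_{t,j}+\theta)(p_{t,j'}+\theta)} .
\]

\begin{thm}\label{pin}
For $0<\theta\le1$ and deterministic times $t_0<t_1<\cdots$,
\[
\sum_r\E\sum_j\frac{(p_{t_{r+1},j}-p_{t_r,j})^2}{p_{t_r,j}+\theta}
\le32n\log(2/\theta).
\]
In particular, $\sum_t\E\Phi_t(\theta)^2\le32n^2\log(2/\theta)$.
\end{thm}

Thus $\Phi_t$ is $\tO(\sqrt n)$ at a typical time $t<T$, however dependent the
coordinates were at the start.

\subsection{Sample Level}

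The sign of (\ref{S}) gives a test whose level does not depend on the
covariance. The covariance enters only through the power.

\begin{thm}\label{local}
Fix the path up to time $t$ and the weights $u_j$.
\begin{enumerate}
\item[(i)] If $\mu=\nu$, the screening test rejects with probability at most
$e^{-L/18}$.
\item[(ii)] If $u_j\equiv1$, $U_t>0$ and $k\ge100\|\Cov(X|\mF_t)\|_F/U_t$, it
rejects with probability at least $1-e^{-L/30}$.
\item[(iii)] Let $g>0$, $\lambda\ge1$ and $\theta=\lambda g/n$. Suppose that
$t<\tau$, $G_t\ge g$, $\Phi_t(\theta)\le Q$, and every $u_j$ is within a factor
of $2$ of $\mu_{t,j}+\theta$. If $k\ge C\lambda Q/g$, the conclusion of (ii)
holds.
\end{enumerate}
\end{thm}

The weights in (iii) involve $\mu$ alone, so they cost nothing in identity
testing.

We now turn to the overlap. For a reference vector $w\in(0,1)^n$, put
$w_{(i,1)}=w_i$ and $w_{(i,0)}=1-w_i$, and define
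\begin{equation}\label{R}
R_w(x,x')=\sum_{i=1}^n\frac{(x_i-w_i)(x_i'-w_i)}{w_i(1-w_i)}
=\sum_{i=1}^n\Big(\frac{\one\{x_i=x_i'\}}{w_{(i,x_i)}}-1\Big).
\end{equation}
A \emph{record} of length $h$ is a sequence $(I_s,y_s)_{s\le h}$ of indices and
bits. Under the \emph{reference law}, these pairs are independent, $I_s$ is
uniform, and $y_s$ is Bernoulli with mean $w_{I_s}$. A repeated index receives a
fresh bit.

\begin{thm}\label{overlap}
Let $P$ be any distribution on $\{0,1\}^n$. Draw $X\sim P$ and independent
uniform indices $I_1,\ldots,I_h$. Draw $X'$ from $P$ conditioned on agreeing
with $X$ at these indices. If a set $\mA$ of records has probability $\beta$
under the reference law, then for every real $r$,
\[
\PP\big\{(I_s,X_{I_s})_{s\le h}\in\mA,\ R_w(X,X')\le r\big\}
\le2\sqrt{\beta e^{hr/n}} .
\]
In particular, $\E\max\{-R_w(X,X'),0\}\le4n/h$.
\end{thm}

The proof is a truncated second moment argument, related to the overlap
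calculations of \citet{FP}. The theorem says that any evidence against the
product reference forces a large overlap with high probability. A bound on the
expected overlap would not serve us, since that expectation can come from pairs
too rare to be observed.

\section{SELECTION OF THE CONDITIONING SETS}

Screening at every time $t<T$ would take more than $n$ queries. We give two ways
of selecting times. The first is guided by overlaps and detects the
unstandardized signal $U_t$ wherever it lies. The second selects times at random
and detects the standardized signal $G_t$ when it is spread out.

\subsection{Selection by Overlaps}

Choose integers $H,m\in\{1,\ldots,n\}$, and put $D_0=\min\{n,32000Ln/H\}$. One
\emph{pass} generates a conditioning path and does the following for each
multiple $a$ of $H$ with $0\le a<T$.
\begin{enumerate}
\item Take $m$ draws from $\mu_a$. If $N_i$ of them have a one in coordinate
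$i$, put $w_i=(N_i+1)/(m+2)$.
\item With $b=a+2H$, draw $X'$ from $\mu_b$ if $\sigma=0$ and from $\nu_b$ if
$\sigma=1$. Put $R_a=R_w(X,X')$.
\item For each $t<T$ in $[a,a+H)$ and each power of two $k\le400T/\gamma_0$,
run the screening test at $\mC_t$ with size $k$ and unit weights, independently
with probability
\[
\min\Big\{1,\frac{|R_a|+D_0}{nk}\Big\}.
\]
\end{enumerate}
The procedure makes $\lceil CL^2/\gamma_0\rceil$ independent passes and rejects
if any screening test rejects. It also stops and rejects if the number of
queries in Step 3 exceeds $20$ times the bound on its null expectation derived
in Appendix \ref{pf-guided}.

\begin{thm}\label{guided}
The procedure makes $\tO\big((H+n/H+n/m)/\gamma_0\big)$ queries, together with
$\tO\big(nm/(H\gamma_0)\big)$ further queries to $\mu$. If $\mu=\nu$, it accepts
with probability at least $0.9$. It rejects with probability at least $0.9$
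whenever
\[
\gamma:=\E\sum_{t<T}U_t/n\ge\gamma_0 .
\]
\end{thm}

No condition on $\mu$ or $\nu$ is needed here. The choice
$H=m=\lceil\sqrt n\rceil$ gives $\tO(\sqrt n/\gamma_0)$ queries for identity.
The choice $H=\lceil n^{2/3}\rceil$, $m=\lceil n^{1/3}\rceil$ gives
$\tO(n^{2/3}/\gamma_0)$ queries for equivalence.

\subsection{Random Selection}

Choose $\lambda\ge1$ and $g_{\max}\in[1,n]$, and put
\[
g_{\min}=\frac{\eps^2n}{128T},\qquad\theta_0=\frac{g_{\min}}n,\qquad
Q=\frac{64}{\eps}\sqrt{ng_{\max}\log(2/\theta_0)} .
\]
For each $g\in\{g_{\min},2g_{\min},4g_{\min},\ldots\}$ with $g\le g_{\max}$,
repeat the following $\lceil CgL^2/\eps^2\rceil$ times. Generate a path and a
uniform time $t<T$. With $\theta=\lambda g/n$, estimate each $\mu_{t,j}$ by its
frequency $\hat\mu_j$ in $\lceil L/\theta\rceil$ draws from $\mu_t$. Then run the
screening test at $\mC_t$ with $u_j=\hat\mu_j+\theta$ and
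$k=\lceil C\lambda Q/g\rceil$. Reject if any of these tests rejects.

\begin{thm}\label{random}
This procedure makes $\tO(\lambda\sqrt{ng_{\max}}/\eps^3)$ queries, together with
$\tO(n/(\lambda\eps^2))$ further queries to $\mu$. If $\mu=\nu$, it accepts with
probability at least $0.9$. It rejects with probability at least $0.9$ whenever
\begin{equation}\label{spread}
\E\sum_{t<\tau\wedge T}\one\{G_t\le g_{\max}\}\,G_t/n\ge3\eps^2/128 .
\end{equation}
\end{thm}

\section{QUERY COMPLEXITY}

The two signals $U_t$ and $G_t$ are comparable under the following standard
condition, which is also used by \citet{BCSV}.

\begin{condition}\label{bounded}
There is an $\eta\in(0,1/2]$ such that, for every subcube $\mC$ of positive
probability, every $i$ and every $y\in\{0,1\}$, the conditional probability of
$\{x_i=y\}$ given $\mC$ is either zero or at least $\eta$.
\end{condition}

Condition \ref{bounded} does not require any decay of correlations. It holds
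with constant $\eta$ for Ising models in which the field and the total
interaction at each site are bounded, and for the hard-core model with bounded
degree and fixed fugacity. It holds for the uniform distribution on any affine
subspace of $\mathbb F_2^n$. It also holds for an arbitrary distribution after
each bit is flipped independently with probability $\eta$.

\begin{thm}\label{tight}
If $\mu$ satisfies Condition \ref{bounded}, then identity to $\mu$ can be tested
with $\tO(\sqrt n/(\eta\eps^2))$ queries to an arbitrary $\nu$. If $\mu$ and
$\nu$ both satisfy it, then equivalence can be tested with
$\tO(n^{2/3}/(\eta\eps^2))$ queries.
\end{thm}

The uniform distribution satisfies Condition \ref{bounded}, and testing against
it requires $\Omega(\sqrt n/\eps^2)$ subcube queries \citep{CCKLW,CDKS}. For
fixed $\eta$, the worst-case complexity of identity testing over this class is
therefore $\widetilde\Theta(\sqrt n/\eps^2)$.

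Without Condition \ref{bounded}, Theorem \ref{reveal}(i) still makes $U_t$ large
whenever $G_t$ is very large. The remaining times are covered by random
selection.

\begin{thm}\label{general}
For arbitrary distributions on $\{0,1\}^n$, identity can be tested with
$\tO(n^{5/6}/\eps^3)$ queries, and equivalence can be tested with
$\tO(n^{14/15}/\eps^3)$ queries.
\end{thm}

For fixed $\eps$, the exponent of $n$ thus lies in $[1/2,5/6]$ for unrestricted
identity testing and in $[3/4,14/15]$ for unrestricted equivalence testing. We
leave the exact values open.

\appendix
\section*{APPENDIX}
\renewcommand{\thesubsection}{A.\arabic{subsection}}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{subsection}{0}\setcounter{equation}{0}

\subsection{Proof of Theorem \ref{reveal}}

Since $p_{t,j}\le1$, we have $U_t\le G_t$. Since $|v_{t,j}|\le p_{t,j}$, we have
$G_t\le\sum_j|v_{t,j}|\le2\sqrt{nU_t}$. This proves (i).

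Let $\xi$ be a function of $(\sigma,X)$ and put $\xi_t=\E(\xi|\mF_t)$. Step
$t+1$ reveals the pair $j$ with probability $p_{t,j}/n$, and then changes
$\xi_t$ by $\Cov(\xi,\chi_j(X)|\mF_t)/p_{t,j}$. Hence
\begin{equation}\label{incr}
\E\{(\xi_{t+1}-\xi_t)^2|\mF_t\}
=\frac1n\sum_j\frac{\Cov(\xi,\chi_j(X)|\mF_t)^2}{p_{t,j}} .
\end{equation}
For $\xi=\sigma$ the right side is $G_t/n$. Martingale increments are orthogonal
and $\Var(\sigma|\mF_t)\le1/4$, so (ii) follows.

For (iii), let $\pi_\infty=\nu(X)/\{\mu(X)+\nu(X)\}$. Then
$\E|\pi_\infty-1/2|=\TV(\mu,\nu)/2$, so $\E(\pi_\infty-1/2)^2\ge\eps^2/4$. We
have $\pi_T=\pi_\infty$ unless some index is missing from $I_1,\ldots,I_T$,
which has probability at most $ne^{-T/n}\le\eps^2/4$. Thus
$\E(\pi_T-1/2)^2\ge3\eps^2/16$. If $\tau\le T$, then
$(\pi_\tau-1/2)^2\ge1/16\ge(\pi_T-1/2)^2/4$. By optional stopping,
\[
\E\sum_{t<\tau\wedge T}G_t/n=\E(\pi_{\tau\wedge T}-1/2)^2\ge3\eps^2/64
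\ge\eps^2/32 . \tag*{$\Box$}
\]

\subsection{Proof of Theorem \ref{pin}}

Fix $j$ and $r$. Write $p=p_{t_r,j}$, $p'=p_{t_{r+1},j}$ and
$z=(p'+\theta)/(p+\theta)$, so that $\E z=1$. Since $p+\theta\le2$ and
$|p'-p|\le1$,
\[
\frac{(p'-p)^2}{p+\theta}\le2\min\{(z-1)^2,|z-1|\}\le16(z-1-\log z).
\]
For the last inequality, note that the convex function $z-1-\log z$ has second
derivative at least $1/4$ on $(0,2]$. Take expectations and sum over $r$. The
logarithms telescope to at most $\log\{(1+\theta)/\theta\}$. Summing over the
$2n$ values of $j$ proves the first claim. The second follows by taking $t_r=r$
and using (\ref{incr}) with $\xi=\chi_j(X)$. \hfill$\Box$

\subsection{Proof of Theorem \ref{local}}

If $\mu=\nu$, then $\Delta$ is symmetric, so $\PP(S>0)\le1/2$. Hoeffding's
inequality gives (i). By the same inequality, it suffices for (ii) and (iii) to
show that $\PP(S>0)\ge0.8$.

Consider any vector of features. Let $\delta$ be the difference of its means
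under $\nu_t$ and $\mu_t$, and let $\Sigma$ be the sum of its two covariance
matrices. The inner product of two independent differences of $k$-sample means
has expectation $\|\delta\|^2$ and variance
$\|\Sigma\|_F^2/k^2+2\delta^T\Sigma\delta/k$. By Chebyshev's inequality,
\begin{equation}\label{cheb}
\text{it exceeds $\|\delta\|^2/2$ with probability at least $0.9$ if }
k\ge100\|\Sigma\|_F/\|\delta\|^2 .
\end{equation}

For (ii), $S$ is twice this inner product for the feature vector $x$. We have
$\pi_t(1-\pi_t)\Sigma\preceq\Cov(X|\mF_t)$ and
$U_t\le\pi_t(1-\pi_t)\|\delta\|^2$. Hence
$\|\Sigma\|_F/\|\delta\|^2\le\|\Cov(X|\mF_t)\|_F/U_t$, and (\ref{cheb}) applies.

For (iii), drop the subscript $t$, and put $K=320$ and $d_j=\nu_j-\mu_j$. Define
$u_j'=\max\{u_j,\nu_j/K\}$ and $s=\sum_jd_j^2/u_j'$. Then
\[
(p_j+\theta)/(2K)\le u_j'\le2(\mu_j+\nu_j+\theta).
\]
Because $\pi\in[1/4,3/4]$, we have $\sum_jd_j^2/(\mu_j+\nu_j)\ge4G\ge4g$. The
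indices with $\mu_j+\nu_j<g/n$ contribute at most $2g$ to this sum. For the
others, $u_j'\le4\lambda(\mu_j+\nu_j)$. Therefore $s\ge g/(2\lambda)$.

For the features $\chi_j/\sqrt{u_j'}$, the matrix $\Sigma$ is dominated by four
times their covariance given $\mF_t$. Thus
$\|\Sigma\|_F\le8K\Phi_t(\theta)\le8KQ$. If $k\ge1600K\lambda Q/g$, then
(\ref{cheb}) shows that $S'=\sum_j\Delta_j\Delta_j'/u_j'$ exceeds $s/2$ with
probability at least $0.9$.

It remains to compare $S$ with $S'$. They differ only on the set
$J=\{j:\nu_j>Ku_j\}$. Write $\Delta_j=\bar\nu_j-\bar\mu_j$ and
$\Delta_j'=\bar\nu_j'-\bar\mu_j'$ in terms of the nonnegative sample
frequencies. Then
\[
S'-S\le\sum_{j\in J}(\bar\nu_j\bar\mu_j'+\bar\mu_j\bar\nu_j')/u_j .
\]
The right side is nonnegative. Since $\mu_j\le2u_j$, its mean is at most
$4\sum_{j\in J}\nu_j$. For $j\in J$ we have $\mu_j\le\nu_j/2$, so
$d_j^2/u_j'\ge K\nu_j/4$. The mean is therefore at most $16s/K$. By Markov's
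inequality, $S'-S<s/2$ with probability at least $0.9$. Hence
$\PP(S>0)\ge0.8$. \hfill$\Box$

\subsection{Proof of Theorem \ref{overlap}}

For a record $(I_s,y_s)_{s\le h}$, let $P(y)$ be the probability under $P$ that
$x_{I_s}=y_s$ for all $s$. Its likelihood ratio against the reference law is
$\Lambda=P(y)/\prod_sw_{(I_s,y_s)}$. For $z>0$, the probability that the record
of $X$ lies in $\mA$ and has $\Lambda\le z$ is at most $z\beta$.

Given the indices, $(X,X')$ equals $(x,x')$ with probability $P(x)P(x')/P(y)$ if
both points produce the record $y$, and with probability zero if their records
differ. On $\{\Lambda>z\}$ we have $1/P(y)\le z^{-1}\prod_sw_{(I_s,y_s)}^{-1}$.
Averaging over the independent indices and using (\ref{R}) gives
\[
\PP(\Lambda>z,\ R_w\le r)\le\frac1z\sum_{x,x':\,R_w(x,x')\le r}P(x)P(x')
\Big(1+\frac{R_w(x,x')}n\Big)^h\le\frac{e^{hr/n}}z .
\]
Here $1+R_w/n\ge0$ by (\ref{R}). Adding the two bounds and minimizing over $z$
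proves the first claim. For the second, take $\beta=1$ and integrate over
$r<0$. \hfill$\Box$

\subsection{Proof of Theorem \ref{guided}}\label{pf-guided}

\paragraph{Step 1: cost and level.}
Let $\mu=\nu$. Given $\mF_b$ and $w$, the points $X,X'$ are independent with law
$\mu_b$. Hence $\E(R_a|\mF_b,w)=\sum_jp_{b,j}^2/w_j-n$. Given $\mF_a$, the
vector $w$ is independent of $\mF_b$. The binomial bound
$\E\{1/(1+\mathrm{Bin}(m,p))\}\le1/\{(m+1)p\}$ gives
\[
\E(1/w_j|\mF_a)\le\min\Big\{m+2,\frac{m+2}{(m+1)p_{a,j}}\Big\}
\le\frac6{p_{a,j}+1/m}.
\]
Since $p_{t,j}$ is a martingale and $\sum_jp_{a,j}=n$, it follows that
\[
\E R_a\le\frac n{m+1}+6\,\E\sum_j\frac{(p_{b,j}-p_{a,j})^2}{p_{a,j}+1/m}.
\]
Theorem \ref{overlap}, applied to $\mu_a$ with $h=2H$, gives
$\E|R_a|\le\E R_a+4n/H$. Apply Theorem \ref{pin} separately to the even and the
odd multiples of $H$. We obtain
\[
\frac Hn\sum_a(\E|R_a|+D_0)\le CL^2(H+n/H+n/m).
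\]
There are at most $CL$ sizes $k$, and a test of size $k$ costs $4kL$ queries.
So Step 3 of a pass has expected cost at most $CL^4(H+n/H+n/m)$. This bound,
multiplied by the number of passes, is the one used in the stopping rule. Steps
1 and 2 have deterministic cost, and the stated query bounds follow.

By Markov's inequality, the stopping rule is triggered with probability at most
$0.05$. The number of screening tests is bounded by a fixed power of
$T/\gamma_0$, up to a factor $CL^3$. By Theorem \ref{local}(i), the probability
that any of them rejects is at most $0.05$ when $C_0$ is large.

For the rest of the proof assume $\gamma\ge\gamma_0$. The stopping rule can only
add rejections, so we ignore it. It suffices to show that one pass rejects with
probability at least $c\gamma_0/L^2$.

\paragraph{Step 2: splitting the noise into levels.}
Let $\mG_t$ be generated by $\mF_t$ and the reference vectors drawn at grid
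points $a\le t$. Given $\mF_t$, these vectors are independent of
$(\sigma,X,I_{t+1},I_{t+2},\ldots)$. For $t<T$, let $w$ be the reference vector
of the block containing $t$, and define
\[
Z=X-w,\quad M_t=\E(ZZ^T|\mG_t),\quad A_t=M_t/\|M_t\|_F,\quad q_t=Z^TA_tZ .
\]
Then $0\le q_t\le n$ and $\E(q_t|\mG_t)=\|M_t\|_F$. Put
$F_t=\max\{\|M_t\|_F,D_0\}$. As $M_t\succeq\Cov(X|\mF_t)$,
\[
U_t\le\|\Cov(X|\mF_t)\|_F\le F_t\le n .
\]
Call $t$ \emph{useful} if $U_t\ge\gamma_0n/(2T)$. For useful $t$, let $k_t$ be
the least power of two that is at least $100F_t/U_t$. Then
$k_t\le200F_t/U_t\le400T/\gamma_0$, so Step 3 of the pass considers this size.
By Theorem \ref{local}(ii), a test of size $k_t$ rejects with probability at
least $1/2$.

Put $\omega_t=\one\{t\text{ useful}\}U_t/(nF_t)$, so that $\omega_t\le1/n$. Let
$\mD$ consist of those numbers $D_0,2D_0,4D_0,\ldots$ that are less than $n$.
Then
\[
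F_t\le D_0+2\sum_{D\in\mD}D\,\PP(q_t>D|\mG_t).
\]
Multiply by $\omega_t$, sum over $t<T$, and take expectations. The left side
becomes at least $\gamma_0/2$. Hence one of the following holds:
\begin{align}
&\E\sum_t\omega_tD_0\ge c\gamma_0/L,\label{base}\\
&\E\sum_t\omega_tD\,\one\{q_t>D\}\ge c\gamma_0/L
\quad\text{for some }D\in\mD.\label{level}
\end{align}

\paragraph{Step 3: a large $q_t$ forces a large overlap.}
Suppose that (\ref{level}) holds, and fix that $D$. As $\mD$ is nonempty,
$D\ge D_0=32000Ln/H$. Fix $t$ and write $A=A_t$.

A \emph{probe at level} $d\in(0,n]$ reads $2l$ consecutive entries of a record,
where $l=\lceil1000n/d\rceil$, and computes
\[
\Psi=\frac{n^2}{l^2}\sum_{s,s'}A_{I_sI_{s'}}(y_s-w_{I_s})(y_{s'}-w_{I_{s'}}).
\]
Here $s$ runs over the first $l$ entries and $s'$ over the last $l$. The probe
\emph{fires} if $\Psi\ge d/2$. Probes are used only in the analysis.

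Consider the record of $X$ after time $t$, and condition on $(\mG_t,\sigma,X)$.
Then $\Psi$ is a two-sample $U$-statistic with mean $q_t$. Since $|Z_i|\le1$,
$\|A\|_F=1$ and $\|AZ\|^2\le q_t$, its variance is at most
\[
\frac{n^2}{l^2}\sum_{i,i'}A_{ii'}^2Z_i^2Z_{i'}^2+\frac{2n}l\sum_iZ_i^2(AZ)_i^2
\le\frac{d^2}{10^6}+\frac{2dq_t}{10^3}.
\]
By Chebyshev's inequality, the probe fires with probability at least $0.99$ if
$q_t\ge d$, and at most $0.01$ if $q_t\le d/4$. Under the reference law, the
terms of $\Psi$ are centered and uncorrelated. Its variance is then at most
$n^2/l^2$, so the probe fires with probability at most $0.01$. In both settings,
probes on disjoint entries are independent. By Hoeffding's inequality, in each
of these three cases the majority of $N$ such probes gives the unlikely outcome
with probability at most $e^{-N/3}$.

Let $E_t$ be the event that most of the first $L$ probes at level $D$ after time
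$t$ fire. It is $\mG_{t+h}$-measurable, where
$h=2L\lceil1000n/D\rceil\le4000Ln/D$. Conditionally on $(\mG_t,\sigma,X)$,
\begin{equation}\label{proxy}
\PP(E_t)\ge1-e^{-L/3}\ \text{ if }q_t>D,\qquad
\PP(E_t)\le e^{-L/3}\ \text{ if }q_t\le D/4 .
\end{equation}

Next, fill the $H$ steps after $t$ with as many probes at level $D/4$ as will
fit. Their number $N$ satisfies $N\ge HD/(32000n)\ge L$. Let $\mA$ be the set of
records on which most of them fire. Its reference probability is at most
$e^{-N/3}$. If $q_t>D/4$, then the record of $X$ lies in $\mA$ except with
probability $e^{-N/3}$.

Let $a$ be the start of the block containing $t$, so that $H<b-t\le2H$. Apply
Theorem \ref{overlap} conditionally on $(\mG_t,\sigma)$. Take $P=\mu_t$ or
$P=\nu_t$ according to $\sigma$, records of length $b-t$, and $r=c_1D$ with
$c_1=1/384000$. Since $(b-t)r/n\le N/6$, the probability that the record lies in
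$\mA$ and $R_a\le c_1D$ is at most $2e^{-N/12}$. Together with (\ref{proxy}),
this gives
\begin{equation}\label{flag}
\PP(E_t,\ R_a\le c_1D)\le4e^{-L/12}.
\end{equation}

\paragraph{Step 4: the chances of rejection add up.}
In case (\ref{level}), put $Y_t=\omega_tD\one_{E_t}$. If only (\ref{base})
holds, put $D=D_0$, $h=1$ and $Y_t=\omega_tD_0$. In both cases $Y_t$ is
$\mG_{t+h}$-measurable, $Y_t\le D/n$, and $hD/n\le4000L$. By (\ref{base}), or by
(\ref{level}) and (\ref{proxy}), the sum $Y=\sum_{t<T}Y_t$ has
$\E Y\ge c\gamma_0/L$. Moreover,
\begin{equation}\label{comp}
\E(Y_t|\mG_t)\le5U_t/n .
\end{equation}
In case (\ref{base}) this follows from $D_0\le F_t$. In case (\ref{level}) it
follows from (\ref{proxy}) and Markov's inequality, which give
$D\,\PP(E_t|\mG_t)\le4F_t+ne^{-L/3}\le5F_t$.

By (\ref{comp}) and Theorem \ref{reveal}(i)--(ii),
$\E(\sum_{s\ge t+h}Y_s|\mG_{t+h})\le5/4$. Therefore
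\[
\E Y^2\le2\sum_t\E\Big\{Y_t\Big(\sum_{t\le s<t+h}Y_s+\sum_{s\ge t+h}Y_s\Big)\Big\}
\le2(4000L+5/4)\,\E Y\le CL\,\E Y .
\]
For $B\ge1$ we have $\min\{1,Y\}\ge Y/B-Y^2/B^2$. Taking $B=2CL$ yields
\[
\E\min\{1,Y\}\ge c\gamma_0/L^2 .
\]

Finally, condition on everything drawn before the choices in Step 3 of the pass.
By (\ref{flag}), outside an event of probability $4Te^{-L/12}$, the following
holds for every $t$ with $Y_t>0$. The test of size $k_t$ at $\mC_t$ is run with
probability at least $c_1D/(nk_t)\ge c_1Y_t/200$, and it then rejects with
probability at least $1/2$. These trials are conditionally independent. The pass
therefore rejects with probability at least
\[
\E(1-e^{-c_1Y/400})-4Te^{-L/12}\ge c\gamma_0/L^2 ,
\]
provided $C_0$ is large enough. \hfill$\Box$

\subsection{Proof of Theorem \ref{random}}

There are at most $CL$ values of $g$, and $c\eps^2/L\le g\le g_{\max}\le Q$.
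Multiplying the number of repetitions by the cost of one repetition gives the
query bounds. The level follows from Theorem \ref{local}(i) and a union bound.

Assume (\ref{spread}). The times with $G_t<g_{\min}$ contribute at most
$Tg_{\min}/n=\eps^2/128$. By Theorem \ref{pin} and Markov's inequality, the
times with $G_t\le g_{\max}$ and $\Phi_t(\theta_0)>Q$ contribute at most
\[
\frac{g_{\max}}n\cdot\frac{32n^2\log(2/\theta_0)}{Q^2}=\frac{\eps^2}{128}.
\]
The remaining times contribute at least $\eps^2/128$. Since $T/n\le CL$, there is
a value of $g$ for which a random path and a uniform time $t<T$ satisfy
\[
t<\tau,\qquad g\le G_t<2g,\qquad\Phi_t(\theta_0)\le Q
\]
with probability at least $c\eps^2/(gL^2)$. With probability at least $0.99$,
some repetition has these properties. Consider the first such repetition. There
$\theta\ge\theta_0$, so $\Phi_t(\theta)\le Q$. By the Chernoff bound,
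$|\hat\mu_j-\mu_{t,j}|\le(\mu_{t,j}+\theta)/2$ for all $j$, except with
probability $4ne^{-cL}$. Theorem \ref{local}(iii) now applies. \hfill$\Box$

\subsection{Proof of Theorem \ref{tight}}

Take $\gamma_0=\eta\eps^2/512$, and suppose that $\TV(\mu,\nu)\ge\eps$. Let
$t<\tau$. If $\mu_{t,j}>0$, then $p_{t,j}\ge\eta/4$ by Condition \ref{bounded}.
For every $j$ we have $v_{t,j}^2/p_{t,j}\le p_{t,j}$. Hence
\[
\frac{G_t}n\le\frac{8U_t}{\eta n}+\frac1n\sum_{j:\,\mu_{t,j}=0}p_{t,j}.
\]
The last term is the conditional probability that $\mu(\mC_{t+1})=0$. This can
happen for at most one $t<\tau$, and only if $\mu(X)=0$. Writing
$\zeta=\nu\{x:\mu(x)=0\}$, Theorem \ref{reveal}(iii) gives
\[
\eps^2/32\le8\gamma/\eta+\zeta/2 .
\]

For identity, first take $\lceil100/\eps^2\rceil$ draws from $\nu$, and reject
if any of them lies outside the support of $\mu$. This never rejects when
$\mu=\nu$, and it rejects with probability at least $0.9$ when
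$\zeta>\eps^2/32$. If $\zeta\le\eps^2/32$, then $\gamma\ge\gamma_0$, and we
apply Theorem \ref{guided} with $H=m=\lceil\sqrt n\rceil$.

If $\nu$ also satisfies Condition \ref{bounded}, then every positive $p_{t,j}$
with $t<\tau$ is at least $\eta/4$. Thus $G_t\le8U_t/\eta$, and
$\gamma\ge\gamma_0$ directly. Apply Theorem \ref{guided} with
$H=\lceil n^{2/3}\rceil$ and $m=\lceil n^{1/3}\rceil$. \hfill$\Box$

\subsection{Proof of Theorem \ref{general}}

Take $\gamma_0=g_{\max}\eps^2/(512n)$. Run both procedures of Section 4, and
reject if either does. If $\mu=\nu$, both accept with probability at least
$0.8$.

Suppose that $\TV(\mu,\nu)\ge\eps$. If (\ref{spread}) holds, Theorem
\ref{random} applies. Otherwise, Theorem \ref{reveal}(iii) gives
\[
\E\sum_{t<T}\one\{G_t>g_{\max}\}\,G_t/n\ge\eps^2/128 .
\]
At these times $U_t\ge g_{\max}G_t/(4n)$ by Theorem \ref{reveal}(i). So
$\gamma\ge\gamma_0$, and Theorem \ref{guided} applies.

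For identity, take $H=m=\lceil\sqrt n\rceil$, $\lambda=1$ and
$g_{\max}=n^{2/3}$. The number of queries to $\nu$ is
\[
\tO\Big(\frac{n^{3/2}}{g_{\max}\eps^2}+\frac{\sqrt{ng_{\max}}}{\eps^3}\Big)
=\tO(n^{5/6}/\eps^3).
\]
For equivalence, take $H=\lceil n^{2/3}\rceil$, $m=\lceil n^{1/3}\rceil$,
$\lambda=n^{1/15}$ and $g_{\max}=n^{11/15}$. The total number of queries is
\[
\tO\Big(\frac{n^{5/3}}{g_{\max}\eps^2}+\frac{\lambda\sqrt{ng_{\max}}}{\eps^3}
+\frac n{\lambda\eps^2}\Big)=\tO(n^{14/15}/\eps^3). \tag*{$\Box$}
\]

\end{document}
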